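\documentclass{article}
\usepackage[top=3cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\J}{\mathbf{J}}
\renewcommand{\L}{\mathbf{L}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\No}{\mathcal{N}}
\newcommand{\Rf}{\mathcal{R}}
\newcommand{\bX}{\overline{\Xi}}

\newtheorem{theorem}{Theorem}[section]
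\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{remark}{Remark}[section]

\title{A central limit theorem for biorthogonal ensembles\\ and its converse for orthogonal polynomial ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Breuer--Duits and Lambert proved a central limit theorem (CLT) for polynomial linear statistics of a biorthogonal ensemble whose recurrence matrix has a Laurent right-limit. We replace this hypothesis by a weaker commutation relation and show that, for orthogonal polynomial ensembles, the new condition is also necessary. In particular, for an arbitrary compactly supported reference measure and an arbitrary continuous test function $f$, we determine when the linear statistic converges in distribution as the number of points tends to infinity: its variance must converge and every right-limit must be a stationary point of the Toda flow generated by $f$. The limit is then always Gaussian. We describe the admissible test functions in terms of the reflectionless set of the right-limit. This gives CLTs for measures about which nothing is assumed outside one interval. An example with a Poisson limit shows that the continuity of $f$ cannot be given up, even at a single point.
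\end{abstract}

{\bf Keywords:} biorthogonal ensembles; cumulant method; central limit theorems; right-limits; Toda flow; reflectionless Jacobi matrices.

\medskip
{\bf Mathematics Subject Classification.} 60B20, 60F05, 42C05, 47B36

\section{Introduction}

The eigenvalues of unitary invariant random matrices, the singular values of products of Ginibre matrices and many tiling models are examples of {\it biorthogonal ensembles} (BOE), \cite{Bor}. Such an ensemble is a determinantal process $\Xi_N=(\xi_k)_{k=1}^N$ on $(\R,\mu_N)$ with correlation kernel
\[
K_N(x,y)=\sum_{k=0}^{N-1}P_k^N(x)Q_k^N(y),\qquad \int P_k^NQ_n^N\,d\mu_N=\delta_{k,n}.
\]
We study the linear statistics $\Xi_N(f)=\sum_k f(\xi_k)$ and write $\bX_N(f)=\Xi_N(f)-\E\,\Xi_N(f)$. We always assume a recurrence relation $xP^N_i=\sum_j\J^{(N)}_{ij}P^N_j$, where the $\J^{(N)}$ are band matrices of bounded width. When $P_k^N=Q_k^N$ are the orthonormal polynomials of $\mu_N$, the process is an {\it orthogonal polynomial ensemble} (OPE) and $\J^{(N)}$ is the Jacobi matrix of $\mu_N$. A doubly infinite matrix $\L$ is a {\it right-limit} of $\J^{(N)}$ if, along a subsequence,
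\[
\J^{(N)}_{N+i,N+j}\to\L_{ij}\qquad\text{for all } i,j\in\Z .
\]

Extending work of Breuer and Duits \cite{BD}, Lambert \cite{Lam} proved that if $\L$ is bounded and $F$ is a polynomial, then $\bX_N(F)$ converges in distribution along this subsequence. The cumulants of the limit are sums over lattice paths weighted by $F(\L)$. By \cite{BD,Lam}, the limit is Gaussian if $\L$ is a Laurent matrix, that is, constant along its diagonals. It is enough that $F(\L)$ be Laurent, \cite[Theorem~2.1]{BD}. These CLTs have since been extended to multiple orthogonal polynomial ensembles by Duits, Fahs and Kozhan \cite{DFK}, and to free fermions by Deleporte and Lambert \cite{DL}. In contrast, for analytic multi-cut potentials a typical statistic has non-Gaussian limits which depend on the subsequence, while special statistics are Gaussian, \cite{Pas,Shc,BG,BLS}. It is observed in \cite{Lam} that Gaussian fluctuations require a very particular right-limit, and the Laurent condition is put forward as the natural one.

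In this paper we identify the exact condition for OPEs. First, for any BOE, the CLT holds as soon as $F(\L)$ is the sum of a lower and an upper triangular matrix which commute. For OPEs this says that $\L$ is a stationary point of a Toda flow, a property which makes sense for any continuous test function $f$ and remains sufficient in this generality. Our main result is the converse. If the limit law is Gaussian for $N+j$ points for every $j$, or merely does not depend on $j$, then $\L$ is stationary. For a fixed compactly supported measure, this gives a necessary and sufficient condition for convergence in distribution, with no regularity assumption on the measure, and it shows that no other limit than a Gaussian can occur.

The converse is proved by running the Toda flow in complex time. The hypothesis freezes the off-diagonal coefficients. A resolvent estimate then shows that the diagonal coefficients are entire functions of minimal exponential type, and this forces them to be constant.

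The results are stated in section~\ref{sect:results}. Section~\ref{sect:background} collects the standard formulae that we use. Section~\ref{sect:examples} contains two applications and two counterexamples, and the main theorems are proved in section~\ref{sect:proofs}.

\section{Main results}\label{sect:results}

Test functions are real-valued and Gaussian laws may be degenerate. In theorems~\ref{thm:BOE} and~\ref{thm:main}, $N$ may be restricted to any subsequence.

\begin{theorem}\label{thm:BOE}
Let $\Xi_N$ be a BOE and let $F$ be a polynomial such that $F(\J^{(N)})$ has a right-limit $\M$. Suppose that $\M=\T_-+\T_+$, where $\T_-$ is lower triangular, $\T_+$ is upper triangular and $\T_-\T_+=\T_+\T_-$. Then
\[
\bX_N(F)\Rightarrow\No\Big(0,\sum_{i<0\le k}\M_{ik}\M_{ki}\Big).
\]
\end{theorem}
\begin{proof} Section~\ref{sect:BOE}. \end{proof}

Since Laurent matrices commute, this contains the CLT of \cite{Lam} and \cite[Theorem~2.1]{BD}. Splitting the matrix into triangular parts is already the key step in \cite{BD,DFK}. Our point is that, for OPEs, there is no other way to obtain a CLT.

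Let $\mu$ be a measure with compact infinite support. We denote by $\Xi_{\mu,n}$ its OPE with $n$ points, and we write the recurrence of its orthonormal polynomials as
\[
xp_n=a_{n+1}p_{n+1}+b_np_n+a_np_{n-1}.
\]
A right-limit $\L$ of Jacobi matrices is symmetric and tridiagonal. We set $\alpha_n=\L_{n-1,n}\ge0$ and $\beta_n=\L_{nn}$.

\begin{definition}
Let $\L$ be bounded, let $f$ be continuous and let $\M=f(\L)$. We call $\L$ {\rm $f$-stationary} if, for all $n\in\Z$,
\begin{equation}\label{stat}
\alpha_n(\M_{nn}-\M_{n-1,n-1})=0,\qquad \alpha_{n+1}\M_{n,n+1}=\alpha_n\M_{n-1,n}.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Let $\mu_N$ be measures with infinite supports contained in a fixed compact interval, whose Jacobi matrices have the right-limit $\L$, and let $\Xi_N^j=\Xi_{\mu_N,N+j}$. Let $f$ be a continuous function such that $\Var\Xi^0_N(f)\to\sigma^2<\infty$. The following are equivalent.
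\begin{itemize}
\item[\rm(a)] For every $j\in\Z$, $\bX{}_N^j(f)$ converges in distribution to a Gaussian law.
\item[\rm(b)] For every $j\in\Z$, $\bX{}_N^j(f)$ converges in distribution, and the limit does not depend on $j$.
\item[\rm(c)] $\L$ is $f$-stationary.
\end{itemize}
In this case all the limits are equal to $\No(0,\sigma^2)$.
\end{theorem}
\begin{proof} Sections~\ref{sect:suff} and~\ref{sect:nec}. \end{proof}

If $f\in C^1$, the assumption on the variance holds automatically (see section~\ref{sect:toda}), with $\sigma^2$ equal to
\[
\sigma_\L(f)^2:=\sum_{i<0\le k}f(\L)_{ik}^2 .
\]

\begin{remark}\label{rk:poly}
If $f=F$ is a polynomial, theorem~\ref{thm:main} holds for any measures with finite moments and a bounded right-limit, for instance the weights $e^{-NV}$ considered in \cite{Lam}. Indeed, by Lambert's limit theorem the limit laws depend only on $\L$. Moreover $\L$ is also the right-limit of uniformly bounded Jacobi matrices: restrict it to the indices $\ge-N$ and add $1/N$ to each $\alpha_n$. The hypothesis of theorem~\ref{thm:BOE} is then a fourth equivalent condition. It is invariant under shifts, so it implies (a), and it follows from (c) by lemma~\ref{lem:lax} with $\T_+=\T_-^{\mathrm T}=\UU/2$.
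\end{remark}

When the measure does not depend on $N$, the shifts $j$ and the right-limits disappear from the statement.

\begin{theorem}\label{thm:fixed}
Let $\mu$ be any measure with compact infinite support, let $\Xi_N=\Xi_{\mu,N}$ and let $f$ be continuous. There exist constants $c_N$ such that $\Xi_N(f)-c_N$ converges in distribution as $N\to\infty$ if and only if $\Var\Xi_N(f)$ has a finite limit $\sigma^2$ and
\begin{equation}\label{criterion}
a_N\int f\,(p_N^2-p_{N-1}^2)\,d\mu\to0,\qquad
\int f\,p_N\,(a_{N+1}p_{N+1}-a_Np_{N-1})\,d\mu\to0 .
\end{equation}
In this case $\bX_N(f)\Rightarrow\No(0,\sigma^2)$. In particular, the limit is Gaussian whenever it exists.
\end{theorem}
\begin{proof} Section~\ref{sect:fixed}. \end{proof}

It remains to describe the functions $f$ for which a given $\L$ is stationary. Let $G(z)=(\L-z)^{-1}$ for $z$ in the upper half-plane $\C_+$. The {\it reflectionless set} $\Rf(\L)$ consists of the $x\in\R$ such that $G_{nn}(x+i0)$ exists and is purely imaginary for all $n$. One says that $\L$ is reflectionless on a set if Lebesgue almost every point of this set lies in $\Rf(\L)$.

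\begin{theorem}\label{thm:spectral}
Let $\L$ be a bounded two-sided Jacobi matrix with all $\alpha_n>0$ and let $f\in C(\R)$. Then $\L$ is $f$-stationary if and only if there is a holomorphic function $\varphi$ on $\C_+$, with bounded real part, such that
\begin{itemize}
\item[\rm(i)] $\Re\varphi(x+i0)=f(x)$ almost everywhere with respect to the spectral measure of $\L$;
\item[\rm(ii)] $\Im\varphi(x+i0)=0$ for Lebesgue almost every $x\notin\Rf(\L)$.
\end{itemize}
If this holds and $f\in C^1(\R)$, then
\begin{equation}\label{variance}
\sigma_\L(f)^2=-\frac1{2\pi}\int_\R f'(x)\,\Im\varphi(x+i0)\,dx .
\end{equation}
\end{theorem}
\begin{proof} Section~\ref{sect:spectral}. \end{proof}

\begin{remark}
Theorem~\ref{thm:fixed} fails for a bounded function with one discontinuity (section~\ref{sect:poisson}). The implication (b)$\Rightarrow$(a) fails for BOEs with longer recurrences (section~\ref{sect:band}). We do not settle the following question about varying measures: if $F$ is a polynomial and $\bX{}^0_N(F)$ alone has a non-degenerate Gaussian limit, must $\L$ be $F$-stationary? Our proof uses all the shifts $j$.
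\end{remark}

\section{Background and discussion}\label{sect:background}

\subsection{The cumulant method}

For a band matrix $\M$ indexed by $\Z$ and $n\ge2$, let
\begin{equation}\label{paths}
\varpi^n(\M)=\sum_{\ell=2}^n\frac{(-1)^\ell}{\ell}\sum_{\substack{k_1+\dots+k_\ell=n\\ k_i\ge1}}\frac{n!}{k_1!\cdots k_\ell!}\sum_\pi\prod_{i=1}^n\M_{\pi(i-1)\pi(i)} .
\end{equation}
The last sum is over the paths with $\pi(0)=\pi(n)<0$ and $\pi(k_1+\dots+k_m)\ge0$ for some $m<\ell$. Thus $\varpi^n(\M)$ is a polynomial in finitely many entries near the origin. By \cite[Lemma~2.1]{Lam}, the $n$-th cumulant of $\Xi_N(F)$ is the value of $\varpi^n$ at the matrix $(F(\J^{(N)})_{N+i,N+j})_{i,j}$. That lemma is an algebraic identity: if $\M$ is a finite matrix and $\p$ is the projection onto the negative indices, then
\begin{equation}\label{det}
\varpi^n(\M)=\frac{d^n}{dt^n}\log\det\big(\p e^{t\M}\p\big)\Big|_{t=0},
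\end{equation}
where the determinant is taken on the range of $\p$.

\subsection{Orthogonal polynomials and the Toda flow}\label{sect:toda}

After rescaling, we may assume that the measures are supported in $[-1,1]$, so that $a_n\le1$ and $|b_n|\le1$. Write $\Xi_n=\Xi_{\mu,n}$ and $f_{ik}=\int fp_ip_k\,d\mu=f(\J)_{ik}$. Then
\begin{equation}\label{moments}
\E\,\Xi_n(f)=\sum_{i<n}f_{ii},\qquad \Cov\big(\Xi_n(f),\Xi_n(g)\big)=\sum_{i<n\le k}f_{ik}g_{ik}.
\end{equation}
The OPE of $e^{h}\mu$ has a density proportional to $e^{\Xi_n(h)}$ with respect to that of $\mu$. For Lipschitz functions and real $t$,
\begin{equation}\label{lip}
\Var\Xi_n(g)\le\Lip(g)^2,\qquad \log\E\,e^{t\bX_n(g)}\le \tfrac12t^2\Lip(g)^2 .
\end{equation}
The first bound holds because
\[
\Var\Xi_n(g)=\frac12\iint(g(x)-g(y))^2K_n(x,y)^2\,d\mu(x)\,d\mu(y)
\]
and $\Var\Xi_n(x)=a_n^2$. The second follows by applying the first to $e^{tg}\mu$.

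Suppose that $\J^{(N)}$ has the right-limit $\L$. By Weierstrass' theorem, for continuous $f$ each row $(f_{N+i,N+k})_{k}$ converges in $l^2(\Z)$ to the row $i$ of $f(\L)$. Hence $\sigma_\L(g)\le\Lip(g)$ by Fatou's lemma. Approximating by polynomials in the $C^1$ norm, we get $\Var\Xi_N(f)\to\sigma_\L(f)^2$ for $f\in C^1$.

Let $a_n(t)$, $b_n(t)$ and $\E_t$ refer to the measure $e^{tf}\mu$, $t\in\R$. Let $\pi_n$ be its monic orthogonal polynomials and $h_n$ their squared norms, so that $a_n(t)^2=h_n/h_{n-1}$. The partition function of the OPE is $n!\,h_0\cdots h_{n-1}$. Together with \eqref{moments}, this gives
\begin{equation}\label{flow}
a_n(t)^2=a_n^2\,\frac{\E\,e^{t\Xi_{n+1}(f)}\ \E\,e^{t\Xi_{n-1}(f)}}{(\E\,e^{t\Xi_n(f)})^2},\qquad b_n(t)=\E_t\,\Xi_{n+1}(x)-\E_t\,\Xi_n(x),
\end{equation}
and therefore
\begin{equation}\label{toda}
a_n'(0)=\tfrac12a_n(f_{nn}-f_{n-1,n-1}),\qquad b_n'(0)=a_{n+1}f_{n,n+1}-a_nf_{n-1,n}.
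\end{equation}
These are the equations of the Toda hierarchy, see \cite{Tes} for polynomial $f$ and \cite{OR} for more general functions. They explain the terminology in \eqref{stat}. We also need the classical formulae (see e.g.~\cite{BDS})
\begin{equation}\label{heine}
\pi_n(z)=\E_t\prod_{\xi\in\Xi_n}(z-\xi),\qquad
\frac1{h_n}\int\frac{\pi_n(x)}{z-x}e^{tf(x)}d\mu(x)=\E_t\prod_{\xi\in\Xi_{n+1}}\frac1{z-\xi},
\end{equation}
and the Lax form of \eqref{stat}.

\begin{lemma}\label{lem:lax}
Let $\M=f(\L)$ and let $\UU$ be the upper triangular matrix with $\UU+\UU^{\mathrm T}=2\M$. Then $\L$ is $f$-stationary if and only if $\UU\L=\L\UU$ as matrices.
\end{lemma}
\begin{proof}
The matrix $\A=\UU-\M$ is antisymmetric, so $[\UU,\L]=[\A,\L]$ is symmetric. It vanishes below the first subdiagonal, hence it is tridiagonal. Its entries $(n,n-1)$ and $(n,n)$ are $\alpha_n(\M_{nn}-\M_{n-1,n-1})$ and $2(\alpha_{n+1}\M_{n,n+1}-\alpha_n\M_{n-1,n})$.
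\end{proof}

\section{Examples}\label{sect:examples}

\subsection{Measures with an absolutely continuous part}

Let $d\mu=w\,dx+d\mu_{\rm sing}$ have compact support, with $w$ not almost everywhere zero. By Remling's theorem \cite[Theorem~1.4 and section~1]{Rem}, every right-limit $\L$ of its Jacobi matrix has all $\alpha_n>0$ and is reflectionless on $\{w>0\}$. Moreover $\spec\L$ is contained in the set $S$ of non-isolated points of $\supp\mu$. Applying theorems~\ref{thm:spectral} and~\ref{thm:main} along subsequences, we obtain the following CLT.

\begin{corollary}\label{cor:ac}
Let $f\in C^1(\R)$. Suppose that $\varphi$ is holomorphic on $\C_+$ with bounded real part, that $\Re\varphi(x+i0)=f(x)$ for all $x\in S$, and that $\Im\varphi(x+i0)=0$ almost everywhere on $\{w=0\}$. Then $\bX_{\mu,N}(f)\Rightarrow\No(0,\sigma^2)$, where $\sigma^2$ is the right-hand side of \eqref{variance}.
\end{corollary}

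For example, suppose only that $w>0$ almost everywhere on an open interval $I$. Let $v\in C_c^\infty(I)$ and let $f(x)=\frac1\pi\,{\rm p.v.}\!\int\frac{v(y)}{y-x}dy$. Taking $\varphi(z)=\frac1\pi\int\frac{v(y)}{y-z}dy$ and using Plancherel's formula, we get
\[
\bX_{\mu,N}(f)\Rightarrow\No\bigg(0,\ \frac1{4\pi^2}\iint_{\R^2}\Big|\frac{v(x)-v(y)}{x-y}\Big|^2dx\,dy\bigg).
\]
Here $\mu$ is arbitrary outside $I$, although $f$ does not vanish there.

If $S$ is a finite union of intervals on which $w>0$ almost everywhere, the corollary applies whenever the bounded harmonic extension of $f$ to $\C\setminus S$ has zero flux around each interval. For one interval this is no restriction, and we recover the CLT of \cite[section~2.2.1]{BD}. For several intervals, it removes the assumption of rational harmonic measures made in \cite[section~2.2.2]{BD}.

\subsection{Polynomial statistics and finite-gap right-limits}

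Stationary solutions of the Toda hierarchy are known to be of finite-gap type, see \cite{Tes,Rem2}. Theorem~\ref{thm:main} turns this fact into a classification of Gaussian polynomial statistics. If $E$ is a finite union of disjoint non-degenerate compact intervals, let $R_E$ be the monic polynomial with simple zeros at their endpoints.

\begin{corollary}
In the setting of theorem~\ref{thm:main} or remark~\ref{rk:poly}, let $f=F$ be a polynomial of degree $d\ge1$ and assume that $\sigma>0$. Then {\rm(a)} holds if and only if all $\alpha_n>0$ and there exist a union $E$ of at most $d$ intervals and a real polynomial $q$ such that
\[
F-q\sqrt{R_E}\ \text{ is bounded at }\infty,\qquad \spec\L\subset E\cup\{q=0\},\qquad \L\text{ is reflectionless on }E .
\]
\end{corollary}
\begin{proof}
For sufficiency, apply theorem~\ref{thm:spectral} to $\varphi=F-q\sqrt{R_E}$.

Conversely, assume (a). If $\alpha_j=0$, then $\Var\Xi_N^j(F)\to0$, which is impossible since this variance tends to $\sigma^2$. So all $\alpha_n>0$. The band matrix $\A=\UU-F(\L)$ commutes with $\L$. It therefore acts on the two-dimensional space of solutions of $\L\psi=z\psi$. In the coordinates $(\psi_0,\psi_1)$, this action is given by a matrix of real polynomials in $z$. By \eqref{eigen} below, its eigenvalues are $\pm(\varphi-F)$. Hence $(\varphi-F)^2$ is a real polynomial. It has the same leading term as $F^2$, since $\varphi$ is bounded at infinity by \eqref{ratio}, and its non-real zeros have even order.

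Thus $\varphi=F-q\sqrt R$, where $q$ is real and $R$ is monic of even degree at most $2d$, with simple real zeros. If $R=1$, then $\varphi$ is constant, and so is $F$ on the infinite set $\spec\L$, which is absurd. So $R=R_E$ with $E=\{R\le0\}$. The function $\varphi-F$ is real on $\R\setminus E$, while $\Im\varphi\ne0$ almost everywhere on $E$. Conditions (i) and (ii) now give the two remaining assertions.
\end{proof}

For instance, if $E$ consists of any two intervals, we may take $q=1$ and let $F$ be the polynomial part of $\sqrt{R_E}$. Generically the corresponding matrices $\L$ are not periodic and $F(\L)$ is not Laurent.

\subsection{A Poisson limit}\label{sect:poisson}

\begin{proposition}
There exist a measure $\mu$ on $[0,1]$ and a bounded function $f$, continuous except at $0$, such that $\Xi_{\mu,N}(f)-\lfloor N/3\rfloor$ converges to the Poisson law with mean $\log2$.
\end{proposition}
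\begin{proof}
Let $\omega_n=2^{-n^5}$, $r(2m-1)=3m-2$ and $r(2m)=3m-1$. The numbers $r(j)$ and $3j$, $j\ge1$, enumerate the positive integers, and $j\le r(j)<3j$. Let
\[
y_j=2^{-j},\qquad y_j'=y_j+(\omega_{3j}/\omega_{r(j)})^{1/2},\qquad\text{so that}\quad 0<y'_j-y_j\le2^{-2j^4-1}.
\]
Let $\mu$ give mass $\frac j{j+1}\omega_{r(j)}$ to $y_j$ and mass $\frac1{j+1}\omega_{r(j)}$ to $y_j'$. Let $f(y_j)=0$ and $f(y_j')=1$, interpolate linearly, and extend $f$ by constants.

A configuration of $N$ points determines the set
\[
I=\{r(j):\text{the pair $\{y_j,y_j'\}$ is occupied}\}\cup\{3j:\text{it is doubly occupied}\},
\]
which has $N$ elements. The weight of a configuration is the product of its masses and its squared Vandermonde determinant. The configurations with a given $I$ have total weight $\Theta(I)\prod_{n\in I}\omega_n$, with $\Theta(I)\le1$. Points of distinct pairs with indices $\le N$ are at distance at least $2^{-N-2}$, so $\Theta(I_N)\ge2^{-CN^3}$ for $I_N=\{1,\dots,N\}$. On the other hand,
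\[
\sum_{I\ne I_N}\frac{\prod_{n\in I}\omega_n}{\prod_{n\le N}\omega_n}\le\sum_{k\ge1}\Big(\sum_{n\le N}\omega_n^{-1}\sum_{n>N}\omega_n\Big)^k=O(2^{-5N^4}).
\]
Hence $I=I_N$ with probability tending to $1$.

On this event, with $m=\lfloor N/3\rfloor$, the pairs $j\le m$ are full and the pairs $m<j\le N-m$ contain one point each. Moving these points within their pairs changes each distance by a factor $1+O(2^{N-2m^4})$, so it changes the Vandermonde determinant by a factor $1+o(1)$. Therefore $\Xi_{\mu,N}(f)-m$ is asymptotic in total variation to a sum of independent Bernoulli variables with means $1/(j+1)$, $m<j\le N-m$. These means tend to $0$ and their sum tends to $\log2$.
\end{proof}

\subsection{Longer recurrences}\label{sect:band}

Let $\L$ be the Hermitian matrix whose non-zero entries on or above the diagonal are
\[
\L_{n,n+1}=1,\qquad \L_{n,n+2}=\L_{n,n+3}=(-1)^n\sqrt{-1}.
\]
It is the right-limit of a BOE with complex-valued functions. To see this, restrict $\L$ to the indices in $[-N,N)$ and perturb the diagonal by at most $1/N$, so that the spectrum becomes simple. Let $\mu_N$ count the eigenvalues, and let $P^N_k=\overline{Q^N_k}$ be the coordinates of the unit eigenvectors. The family can be completed by adding further atoms.

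Shifting the indices by one transforms $\L$ into $\L^{\mathrm T}$, and $\varpi^n(\L^{\mathrm T})=\varpi^n(\L)$ by \eqref{det}. Hence the limit law of the centered statistic $\sum_k\xi_k$ for $N+j$ points does not depend on $j$. However, a direct computation gives
\[
\varpi^3(\L)=\sum_{i<0\le k,l}\L_{ik}\L_{kl}\L_{li}-\sum_{i,k<0\le l}\L_{ik}\L_{kl}\L_{li}=4,
\]
so this law is not Gaussian.

\section{Proofs of the main results}\label{sect:proofs}

\subsection{A recursion for the cumulants: proof of theorem~\ref{thm:BOE}}\label{sect:BOE}

\begin{lemma}
Let $\M=\T_-+\T_+$ be a band matrix, with $\T_-$ lower and $\T_+$ upper triangular. For all $n\ge2$,
\[
\varpi^{n+1}(\M)=\frac d{ds}\varpi^n\big(\M+s[\M,\T_-]\big)\Big|_{s=0}.
\]
\end{lemma}
\begin{proof}
Both sides involve finitely many entries, so we may assume that the matrices are finite. Let $\M_s=e^{-s\T_-}\M e^{s\T_-}=\M+s[\M,\T_-]+O(s^2)$. We have $\p\T_-=\p\T_-\p$, $\T_+\p=\p\T_+\p$ and $e^{s\T_-}=e^{s\M}e^{-s\T_+}+O(s^2)$. Therefore
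\[
\det(\p e^{t\M_s}\p)=e^{-s\tr\p\M}\det(\p e^{(t+s)\M}\p)+O(s^2).
\]
Take logarithms, differentiate once in $s$ and $n$ times in $t$ at $0$, and use \eqref{det}.
\end{proof}

Under the hypothesis of theorem~\ref{thm:BOE} we have $[\M,\T_-]=0$, so $\varpi^n(\M)=0$ for all $n\ge3$. The cumulants of $\Xi_N(F)$ of order $n\ge 2$ converge to $\varpi^n(\M)$, and $\varpi^2(\M)=\sum_{i<0\le k}\M_{ik}\M_{ki}$. The method of moments completes the proof.

\subsection{Estimates for mixed cumulants}

Consider an OPE on $[-1,1]$. Let $\kappa(f_1,\dots,f_m)$ be the joint cumulant of $\Xi(f_1),\dots,\Xi(f_m)$, which is symmetric and multilinear, and let $\sigma(f)^2=\kappa(f,f)$. The next lemma is a multilinear version of the bounds on cumulants in terms of the variance from \cite{Sos,BD2}.

\begin{lemma}\label{lem:multi}
For each $m\ge1$ there is an absolute constant $C_m$ such that, for all bounded functions,
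\[
|\kappa(f_1,f_2,g_1,\dots,g_m)|\le C_m\,\sigma(f_1)\sigma(f_2)\,\|g_1\|_\infty\cdots\|g_m\|_\infty .
\]
\end{lemma}
\begin{proof}
Let $K$ be the projection on $L^2(\mu)$ defined by the correlation kernel, so that $\|[f,K]\|_{\rm HS}^2=2\sigma(f)^2$. For complex $g$ with $\|g\|_\infty\le1/4$, the operator $D=1+K(e^g-1)$ satisfies $\|D^{-1}\|\le2$. Let $\Pi=D^{-1}Ke^g$.

If $g$ is real, then $\Pi$ is the orthogonal projection of $L^2(e^g\mu)$ onto the range of $K$. Indeed, that projection $\Pi'$ satisfies $K\Pi'=\Pi'$ and $Ke^g\Pi'=Ke^g$, whence $D\Pi'=Ke^g$. So the covariance of $\Xi(f_1)$ and $\Xi(f_2)$ for the measure $e^g\mu$ equals
\[
\Phi(g)=-\tfrac12\tr\big([f_1,\Pi][f_2,\Pi]\big).
\]
Commuting $f$ with the relation $D\Pi=Ke^g$ gives
\[
[f,\Pi]=D^{-1}[f,K]\big(e^g-(e^g-1)\Pi\big).
\]
Hence $\Phi$ is holomorphic and bounded by $C\sigma(f_1)\sigma(f_2)$ for $\|g\|_\infty\le1/4$. The cumulant is $\partial_{s_1}\cdots\partial_{s_m}\Phi(\sum s_ig_i)$ at $s=0$, and Cauchy's inequality concludes.
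\end{proof}

\begin{lemma}\label{lem:growth}
Let $f$ be continuous and let $v,\epsilon>0$. There is a constant $C$ such that every OPE on $[-1,1]$ with $\sigma(f)^2\le v$ satisfies
\[
\log\E\,e^{t\bX(f)}\le Ce^{\epsilon|t|}\qquad\text{for all }t\in\R .
\]
\end{lemma}
\begin{proof}
Let $V(t)$ be the second derivative of the left-hand side. It is the variance of $\Xi(f)$ for the measure $e^{tf}\mu$, whose cumulants we denote by $\kappa_t$. Choose a polynomial $g$ with $C_1\|f-g\|_\infty\le\epsilon/4$. We have $V'=\kappa_t(f,f,f-g)+\kappa_t(f,g,f)$. By lemma~\ref{lem:multi} and \eqref{lip},
\[
|V'|\le\tfrac\epsilon4V+C_1\|f\|_\infty\Lip(g)\sqrt V\le\tfrac\epsilon2V+C' .
\]
Thus $V(t)\le C''e^{\epsilon|t|/2}$, and it remains to integrate twice.
\end{proof}

\subsection{Gaussian fluctuations: (c) implies (a) and (b)}\label{sect:suff}

By \eqref{moments} and the convergence of the rows of $f(\J^{(N)})$,
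\begin{equation}\label{vardiff}
\Var\Xi_N^{j+1}(f)-\Var\Xi_N^j(f)\ \to\ \sum_{k>j}\M_{jk}^2-\sum_{k<j}\M_{jk}^2=\sum_k\A_{jk}\M_{kj},
\end{equation}
where $\A=\UU-\M$. So, even without (c), the variances converge for every $j$.

Assume (c). For a polynomial $g$, the antisymmetric matrix $\A$ commutes with $g(\L)$ by lemma~\ref{lem:lax}. Hence $\A g(\L)$ is antisymmetric and $\sum_k\A_{jk}g(\L)_{kj}=0$. The rows of $\A$ are in $l^2$, so letting $g\to f$ shows that the limit \eqref{vardiff} is zero. All the limiting variances are thus equal to $\sigma^2$.

Fix $j$, let $\kappa_N$ denote the cumulants for $\Xi_N^j$, and let $m\ge1$. If $g$ and $\tilde g$ are polynomials, then by \eqref{paths} and polarization the cumulant $\kappa_N(g,\tilde g,\dots,\tilde g)$ of order $m+1$ is a fixed polynomial in finitely many coefficients $a_{N+k},b_{N+k}$. We apply this to the measure $e^{tf}\mu_N$ and differentiate at $t=0$. By \eqref{toda} and \eqref{stat}, the derivatives of these coefficients tend to $0$. Hence
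\[
\kappa_N(f,g,\underbrace{\tilde g,\dots,\tilde g}_{m})\to0 .
\]
We now let $\tilde g\to f$ uniformly. The variances of $\Xi^j_N(f)$ and $\Xi^j_N(g)$ are bounded, so lemma~\ref{lem:multi} with $(f_1,f_2)=(f,g)$ gives $\kappa_N(f,g,f,\dots,f)\to0$. In this cumulant $f$ occurs at least twice. So we can let $g\to f$ uniformly and use lemma~\ref{lem:multi} with $f_1=f_2=f$. We conclude that the cumulant of $\Xi_N^j(f)$ of order $m+2$ tends to $0$. Therefore $\bX{}_N^j(f)\Rightarrow\No(0,\sigma^2)$.

\subsection{The converse: (a) implies (b), and (b) implies (c)}\label{sect:nec}

The following lemma bounds the diagonal of a complex Jacobi matrix by the {\it logarithm} of a bound on its resolvent.

\begin{lemma}\label{lem:diag}
Let $\lambda_k\in\C$ for $k\in\Z$, and let $g_k$ be holomorphic functions on $\{|z|>2\}$, all bounded by the same constant $\Lambda\ge1$. Suppose that $zg_0(z)\to1$ as $z\to\infty$, and that for all $k$ and $z$,
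\[
|(z-\lambda_k)g_k(z)-\delta_{k,0}|\le|g_{k+1}(z)|+|g_{k-1}(z)| .
\]
Then $|\lambda_0|\le C(1+\log\Lambda)$, where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Let $m=1+\lceil\log_2\Lambda\rceil$. The intervals $(|\lambda_k|-4,|\lambda_k|+4)$ with $|k|\le m$ have total length $16m+8$. So some $\rho\in(2,16m+11]$ lies in none of them. Since $\frac1{2\pi i}\oint_{|z|=\rho}g_0\,dz=1$, there is a point $z$ with $|z|=\rho$ and $|g_0(z)|\ge1/\rho$.

Let $s_l=\max_{|k|\le l}|g_k(z)|$. We have $|z-\lambda_k|\ge4$ for $|k|\le m$, so $s_l\le\frac14+\frac12s_{l+1}$ for $l\le m$. This gives $s_1\le\frac12+2^{-m}\Lambda\le1$. The hypothesis for $k=0$ now yields $|z-\lambda_0|\,|g_0(z)|\le3$. Hence $|\lambda_0|\le4\rho$.
\end{proof}

Let $\tau_j^N(t)=\E\exp(t\bX{}_N^j(f))$. Under (a) or (b), \eqref{vardiff} and lemma~\ref{lem:growth} show that $\tau_j^N$ converges locally uniformly on $\C$ to the Laplace transform $\tau_j$ of the limit law, which is centered. By \eqref{moments} applied to $e^{tf}\mu_N$, the derivative of $\log(\tau^N_{j+1}/\tau^N_j)$ is bounded by $2\|f\|_\infty$ on $\R$. If $\tau_j(t)=e^{\sigma_j^2t^2/2}$ for all $j$, this forces $\sigma_{j+1}=\sigma_j$. So (a) implies (b).

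From now on we assume (b) and write $\tau$ for the common value of the $\tau_j$. By lemma~\ref{lem:growth}, for every $\epsilon>0$,
\begin{equation}\label{growth}
\log\tau(t)\le C_\epsilon e^{\epsilon|t|},\qquad t\in\R .
\end{equation}

\paragraph{Step 1: the off-diagonal coefficients do not move.}
For real $t$, formulae \eqref{flow} and \eqref{moments} give
\[
a_{N+k}(t)^2\to\alpha_k^2\,e^{t(\M_{kk}-\M_{k-1,k-1})}.
\]
The left-hand side is at most $1$ for every $t\in\R$. This proves the first identity in \eqref{stat}, and it shows that $a_{N+k}(t)\to\alpha_k$ for all real $t$.

\paragraph{Step 2: the resolvent in complex time.}
Let $k\in\Z$, $k_-=\min(k,0)$ and $k_+=\max(k,0)$. For real $t$, $|z|>2$ and large $N$, define
\[
g_k^N(z,t)=\frac1{h_{N+k_+}}\int\frac{\pi_{N+k}(x)\pi_N(x)}{z-x}\,e^{tf(x)}d\mu_N(x).
\]
The three-term recurrence and orthogonality give
\begin{equation}\label{rec}
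\big(z-b_{N+k}(t)\big)g_k^N-\delta_{k,0}=c_k\,g^N_{k+1}+c_k'\,g^N_{k-1},
\end{equation}
where $c_k=a_{N+k+1}(t)^2$ if $k\ge0$, $c_k'=a_{N+k}(t)^2$ if $k\le0$, and the other coefficients equal $1$.

By orthogonality, we may replace the factor $\pi_{N+k_-}(x)$ in the integral by $\pi_{N+k_-}(z)$. Let $\ell_z(x)=\log(1-x/z)$. Then \eqref{heine} and \eqref{flow} become
\begin{align}
g_k^N(z,t)&=z^{-|k|-1}\exp\Big(-\sum_{i=N+k_-}^{N+k_+}(\ell_z)_{ii}\Big)\,\frac{v^+_{k_-}(z,t)\ v^-_{k_++1}(z,t)}{\tau^N_{k_-}(t)\ \tau^N_{k_++1}(t)},\label{gk}\\
b_{N+k}(t)&=b_{N+k}+\frac{u_{k+1}(t)}{\tau^N_{k+1}(t)}-\frac{u_k(t)}{\tau^N_k(t)},\label{bk}
\end{align}
where
\[
v_j^\pm(z,t)=\E\exp\bX{}_N^j(tf\pm\ell_z),\qquad u_j(t)=\E\big[\bX{}_N^j(x)\exp\bX{}_N^j(tf)\big].
\]
The functions $v^\pm_j$ and $u_j$ are entire in $t$. Moreover $v_j^\pm$ is holomorphic for $|z|>2$, including at $z=\infty$, where it equals $\tau_j^N(t)$. Since $\Lip(\Re\ell_z)\le1$, the Cauchy--Schwarz inequality and \eqref{lip} give
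\[
|v_j^\pm(z,t)|\le e\,\tau_j^N(2\Re t)^{1/2},\qquad |u_j(t)|\le\tau_j^N(2\Re t)^{1/2}.
\]
Since $\Re\ell_z\ge\log(1-1/|z|)$, the factor in front of the fraction in \eqref{gk} has modulus at most $(|z|-1)^{-|k|-1}\le1$.

By Montel's theorem and a diagonal argument, there is a subsequence along which, for all $k$, the expressions \eqref{gk} and \eqref{bk} converge locally uniformly on $\{\tau(t)\neq0\}$. The limits $g_k(z,t)$ and $\beta_k(t)$ are meromorphic in $t\in\C$. Where $\tau(t)\ne0$, we have $zg_0(z,t)\to1$ as $z\to\infty$, and
\[
|g_k(z,t)|\le\Lambda(t):=\frac{e^2\,\tau(2\Re t)}{|\tau(t)|^2}\qquad\text{for all }k\in\Z,\ |z|>2 .
\]
Note that $\Lambda(t)\ge1$, by the Cauchy--Schwarz inequality. By step~1, the limit of \eqref{rec} for real $t$ has coefficients $c_k,c_k'\in[0,1]$ which {\it do not depend on} $t$. By analytic continuation, the same relation holds for complex $t$. So lemma~\ref{lem:diag} applies, and
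\begin{equation}\label{beta}
|\beta_0(t)|\le C\big(1+\log\Lambda(t)\big)\qquad\text{whenever }\tau(t)\ne0 .
\end{equation}

\paragraph{Step 3: the diagonal coefficients do not move.}
Near a zero of $\tau$, the right-hand side of \eqref{beta} grows only logarithmically. Hence $\beta_0$ has no poles. By Jensen's formula, the mean of $\log|\tau|$ on any circle $|t|=r$ is non-negative. So, by \eqref{growth} and \eqref{beta}, the mean of $|\beta_0|$ on this circle is $O(e^{\epsilon r})$ for every $\epsilon>0$.

By Cauchy's formula, $\beta_0$ is therefore an entire function of minimal exponential type. It is bounded by $1$ on $\R$. By the Phragm\'en--Lindel\"of and Liouville theorems, it is constant. Using \eqref{toda}, we obtain
\[
0=\beta_0'(0)=\alpha_1\M_{0,1}-\alpha_0\M_{-1,0}.
\]
This is the second identity in \eqref{stat} for $n=0$. Hypothesis (b) is invariant under shifts of the index, so it holds for every $n$. This completes the proof of theorem~\ref{thm:main}.

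\subsection{Proof of theorem~\ref{thm:fixed}}\label{sect:fixed}

Every subsequence has a further subsequence along which a right-limit exists. So \eqref{criterion} holds if and only if all right-limits are $f$-stationary, and sufficiency follows from theorem~\ref{thm:main}.

Conversely, suppose that $\Xi_N(f)-c_N$ converges in distribution, and let $\sigma_N^2=\Var\Xi_N(f)$. By lemma~\ref{lem:multi}, each cumulant of order at least $3$ is $O(\sigma_N^2)$. If $\sigma_N\to\infty$ along a subsequence, then $\bX_N(f)/\sigma_N\Rightarrow\No(0,1)$ along it, which contradicts the tightness of $\Xi_N(f)-c_N$. So $\sigma_N$ is bounded. It follows that all the moments of $\bX_N(f)$ are bounded and, by tightness, so is $\E\,\Xi_N(f)-c_N$. By uniform integrability, $\sigma_N$ converges and $\bX_N(f)$ converges in distribution. Since $\Xi_N^j=\Xi_{N+j}$, condition (b) holds along every subsequence. Hence every right-limit is $f$-stationary.

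\subsection{Stationary matrices: proof of theorem~\ref{thm:spectral}}\label{sect:spectral}

We use standard facts from \cite[Chapter~2]{Tes}. For $z\in\C_+$, let $\psi^\pm(z)$ be the unique solutions of $\L\psi=z\psi$ which are square summable at $\pm\infty$ and satisfy $\psi_0^\pm=1$. They decay exponentially at $\pm\infty$, locally uniformly in $z$, and
\[
G_{ik}=G_{ki}=\psi_i^-\psi_k^+/W\quad(i\le k),\qquad W=\alpha_n(\psi^-_{n-1}\psi_n^+-\psi_n^-\psi^+_{n-1})\ne0 .
\]
Let $w_n=2\alpha_nG_{n-1,n}-1$. Then
\begin{equation}\label{green}
w_n^2-4\alpha_n^2G_{nn}G_{n-1,n-1}=1,\qquad
w_n=(z-\beta_n)G_{nn}-\frac{\alpha_{n+1}^2G_{n+1,n+1}-\alpha_n^2G_{n-1,n-1}}{z-\beta_n}.
\end{equation}
The first identity follows from the product formula for $G$. The second follows from the entries $(n,n)$ and $(n,n\pm1)$ of $(\L-z)G=1$.

For a finite measure $\nu$, let $\mathcal C_\nu(z)=\int(x-z)^{-1}d\nu(x)$. Poltoratski's theorem \cite{Pol,JL} states that, for $u\in L^1(\nu)$, the ratio $\mathcal C_{u\nu}/\mathcal C_\nu$ has boundary value $u$ almost everywhere with respect to the singular part of $\nu$. We denote by $\nu_n$ the spectral measure of the $n$-th basis vector, so that $G_{nn}=\mathcal C_{\nu_n}$ and $(\M G)_{nn}=\mathcal C_{f\nu_n}$.

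\paragraph{Construction of $\varphi$.}
Suppose that $\L$ is $f$-stationary. The matrix $\UU$ is upper triangular, has bounded entries and commutes with $\L$. So $\UU\psi^+$ is a well-defined solution which decays at $+\infty$. Thus $\UU\psi^+=\varphi_+\psi^+$, and likewise $\UU^{\mathrm T}\psi^-=\varphi_-\psi^-$, with $\varphi_\pm$ holomorphic on $\C_+$.

The matrix $\B=[\p,\UU]$ has entries $2\M_{ik}$ for $i<0\le k$ and $0$ elsewhere. By the Jacobi identity, $\B\L-\L\B=[\p,\L]\UU-\UU[\p,\L]$. Pairing with $\psi^-(\zeta)$ and $\psi^+(z)$, we get
\begin{equation}\label{cut}
(z-\zeta)\,\psi^-(\zeta)^{\mathrm T}\B\,\psi^+(z)=\big(\varphi_+(z)-\varphi_-(\zeta)\big)\,\psi^-(\zeta)^{\mathrm T}[\p,\L]\,\psi^+(z),
\end{equation}
where all the sums converge absolutely. For $\zeta=z$ the last factor equals $W$. Hence $\varphi_+=\varphi_-=:\varphi$, that is,
\begin{equation}\label{eigen}
\UU\psi^+=\varphi\,\psi^+,\qquad \UU^{\mathrm T}\psi^-=\varphi\,\psi^- .
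\end{equation}
It follows that, for all $n$,
\begin{equation}\label{ratio}
(\M G)_{nn}=\frac{\psi_n^-(\UU\psi^+)_n+\psi_n^+(\UU^{\mathrm T}\psi^-)_n}{2W}=\varphi\,G_{nn}.
\end{equation}
Let $\chi$ be the restriction of $\psi^+$ to the non-negative indices. Then $\varphi\|\chi\|^2=\sum_{i,k\ge0}\overline{\chi_i}\,\UU_{ik}\chi_k$, whose real part is $\langle\chi,\M\chi\rangle$. So $|\Re\varphi|\le\|\M\|$.

By \eqref{ratio} and Poltoratski's theorem, (i) holds on the singular part of the spectral measure. For Lebesgue almost every $x$, the boundary values of $\varphi$ and of all the $G_{nn}$ exist, $G_{nn}\ne0$, and $\Im(\M G)_{nn}=f(x)\Im G_{nn}$. At such a point $(\varphi-f(x))G_{nn}$ is real for every $n$. If $\varphi=f(x)$, there is nothing to prove. Otherwise all the $G_{nn}$ lie on one line $e^{i\theta}\R$. Excluding the points $x=\beta_n$, the second identity in \eqref{green} shows that the $w_n$ lie on the same line. The first identity then shows that $e^{2i\theta}$ is real. There are two cases.
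\begin{itemize}
\item The line is $\R$. Then $\Im\varphi=0$, and the set of such $x$ is not charged by the absolutely continuous part of the spectral measure.
\item The line is $i\R$. Then $x\in\Rf(\L)$ and $\Re\varphi=f(x)$.
\end{itemize}
This proves (i) and (ii).

\paragraph{The existence of $\varphi$ implies stationarity.}
Let $\varphi$ satisfy (i) and (ii), and let $C>\sup|\Re\varphi|$. Let $H=c+\mathcal C_\nu$, where $c\in\R$ and $\nu$ is the spectral measure of a non-zero vector. Assume that $\Re H(x+i0)=0$ almost everywhere on $\Rf(\L)$. We claim that
\begin{equation}\label{claim}
\varphi H=c'+\mathcal C_{f\nu}\qquad\text{for some }c'\in\R .
\end{equation}

The functions $\arg(C\pm\varphi)+\arg H$ are harmonic and bounded, with the two terms in $(-\frac\pi2,\frac\pi2)$ and $(0,\pi)$ respectively. Almost everywhere on $\Rf(\L)$ the second term equals $\frac\pi2$, and almost everywhere outside $\Rf(\L)$ the first term vanishes. So the boundary values lie in $[0,\pi]$, and the functions $(C\pm\varphi)H$ have non-negative imaginary part on $\C_+$. Their sum is $2CH$. By uniqueness in the Herglotz representation, $\varphi H=c'+\mathcal C_{u\nu}$ with $c'\in\R$ and $|u|\le C$.

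Almost everywhere for the singular part of $\nu$, we have $|\mathcal C_\nu|\to\infty$ at the boundary, so $u=\varphi(x+i0)$ by Poltoratski's theorem. Almost everywhere for the absolutely continuous part, $u=\Im(\varphi H)/\Im H=\Re\varphi$, because $\Im\varphi\,\Re H=0$. By (i), $u=f$, and this proves \eqref{claim}.

Take first $H=G_{nn}$. Then $c'=0$, since otherwise $\varphi\sim-c'z$ at infinity and $\Re\varphi$ would be unbounded. So \eqref{ratio} holds, which shows in particular that $\varphi$ is unique. Moreover $\varphi=\varphi_0+\varphi_1/z+O(z^{-2})$ at infinity, with $\M_{nn}=\varphi_0$ for all $n$.

Next take $H=G_{n-1,n-1}+G_{nn}+w_n/\alpha_n$. It corresponds to the sum of two consecutive basis vectors, and it is purely imaginary almost everywhere on $\Rf(\L)$ by \eqref{green}. Subtracting \eqref{ratio} for $n-1$ and $n$ from \eqref{claim}, we get
\[
\varphi\,w_n={\rm const}+2\alpha_n(\M G)_{n-1,n}.
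\]
Since $w_n=-1+O(z^{-2})$, comparing the coefficients of $1/z$ gives $2\alpha_n\M_{n-1,n}=\varphi_1$ for all $n$. This proves \eqref{stat}.

\paragraph{The variance.}
Divide \eqref{cut} by $z-\zeta$ and let $\zeta\to z$. This gives
\[
2\sum_{i<0\le k}\M_{ik}G_{ik}(z)=\varphi'(z).
\]
The function $\varphi-\varphi_0$ has bounded real part and is $O(1/z)$ at infinity, so it belongs to the Hardy space $H^2(\C_+)$. Hence $\varphi(z)=\varphi_0+\frac1\pi\int\frac{\Im\varphi(x+i0)}{x-z}dx$, where the numerator has compact support by \eqref{ratio}. Therefore
\[
\sum_{i<0\le k}\M_{ik}\,g(\L)_{ik}=-\frac1{2\pi}\int_\R g'(x)\,\Im\varphi(x+i0)\,dx
\]
for $g(x)=(x-z)^{-1}$. If $f\in C^1$, both sides are continuous in $g$ for the $C^1$ norm on a large interval, by section~\ref{sect:toda}. Expanding in powers of $1/z$, we obtain the identity for all polynomials $g$, and then for $g=f$. This is formula \eqref{variance}.

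\end{document}
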